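\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\gr}{\operatorname{gr}}

\title{Bass' stability range for rings with few units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the stability range conjectured by Bass for the unstable Quillen $K$-groups of degree $i\geq 2$ holds for every ring of stable rank at least $2$ once an explicit finite set of primes is inverted. It holds integrally under a condition on units which is weaker than Schlichting's and which allows finite residue fields. For the homology of general linear groups we obtain the range of Nesterenko and Suslin over every ring with coefficients in $\Z[1/2]$, and with coefficients in $\Z$ if the elements $u-1$, $u$ a central unit, generate the unit ideal. The proofs rest on new vanishing theorems for the homology of Volodin's space.
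\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to remove the hypothesis of many units from the known stability theorems for linear groups and unstable $K$-groups.

We begin with $K$-theory. Let $BGL_n^+(A)$ be the plus construction of $BGL_n(A)$ with respect to the maximal perfect subgroup. Let $A$ be commutative noetherian with maximal spectrum of dimension $s-1$, so that its stable rank satisfies $\sr(A)\leq s$. Bass \cite[Conjecture XVI]{Bas73} predicted that
\[
\pi_iBGL_{n-1}^+(A)\to \pi_iBGL_n^+(A)
\]
is onto for $n\geq i+s$ and bijective for $n\geq i+s+1$. This is false in general \cite[\S 8]{vdK76}, and the theorems of van der Kallen \cite{vdK80} and Suslin \cite{Sus82}, which apply to all rings, require in addition that $n>2i$. Schlichting \cite[Theorem 1.1]{Sch15} proved the predicted range, with $s=\sr(A)$, for rings with \emph{many units}. These are the rings which contain arbitrarily long finite sequences of central elements all of whose non-empty subsums are units. Such a ring has no non-zero finite quotient. In particular, the theorem applies to no non-zero commutative ring of finite type over $\Z$.

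We measure the supply of units of a ring $A$ by the number
\[
\mu(A)=\inf\Big\{m\geq 1\ \Big|\ \sum_{u}(u^m-1)A\neq A\Big\}\in\{1,2,\dots,\infty\},
\]
where $u$ runs through the central units of $A$. A ring with many units has $\mu=\infty$. An algebra over a commutative local ring with residue field $\F_q$ has $\mu\geq q-1$; see Example \ref{ex:mu}. Our main result is the following.

\begin{theorem}[Theorem \ref{thm:K}]\label{intro:K}
Let $A$ be a ring, and let $s\geq \sr(A)$ and $i\geq 2$ be integers. Then
\[
\pi_iBGL_{n-1}^+(A)\otimes\Lambda\to \pi_iBGL_n^+(A)\otimes\Lambda
\]
is onto for $n\geq i+s$ and bijective for $n\geq i+s+1$ in each of the following cases.
\begin{enumerate}
\item $\Lambda=\Z$ and $\mu(A)>1+(i+1)/s$.
\item $\Lambda=\Z_{(p)}$ for a prime $p>2+(i+1)/s$, and $s\geq 2$.
\item $\Lambda=\Z_{(p)}$ for a prime $p>i+3$, $s=1$, $A$ is commutative and $n\geq 4$.
\end{enumerate}
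\end{theorem}

Schlichting's theorem in degrees $i\geq2$ is contained in the case $\mu(A)=\infty$ of (1). In (2) and (3) nothing is assumed about units. Thus, for $i\geq 2$ and $n\geq 4$, Bass' conjecture is true for every commutative noetherian ring at all primes $p>2+(i+1)/s$, and in particular rationally. The set of excluded primes has to grow with $i$; see Remark \ref{rmk:sharp}.

We deduce Theorem \ref{intro:K} from a statement about the elementary groups $E_n(A)$.

\begin{theorem}[Theorem \ref{thm:E}]\label{intro:E}
Let $A$ be a ring, $\Lambda\subset\Q$ a subring and $\mu=\mu(A\otimes\Lambda)$. Let
\[
d\leq n-\sr(A)\qquad\text{and}\qquad d<(1-1/\mu)\,n.
\]
If $d=n-1$, assume that $\Lambda=\Z$ or that $A$ is commutative. Then
\[
H_d(E_n(A),E_{n-1}(A);\Lambda)=0.
\]
For commutative $A$ the same holds with $SL$ in place of $E$.
\end{theorem}

For rings with many units this is \cite[Theorems 1.3 and 1.4]{Sch15}. Note that the units which enter the statement are those of $A\otimes\Lambda$; they need not come from $A$. Since $\mu(A\otimes\Z_{(p)})\geq p-1$, every ring of finite stable rank has stability of slope $(p-2)/(p-1)$ at the prime $p$, and of slope $1$ rationally. The slope in \cite{vdK80} and \cite{Sus82} is $1/2$. For rings of integers in number fields, rational stability of slope $1$ is due to Li and Sun \cite{LS19}.

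For the general linear groups much less is needed.

\begin{theorem}[Theorem \ref{thm:GL}]\label{intro:GL}
For every ring $A$ we have
\[
H_d(GL_n(A),GL_{n-1}(A);\Z[1/2])=0\qquad\text{for } d\leq n-\sr(A).
\]
If $\mu(A)\geq2$, the same holds with coefficients in $\Z$.
\end{theorem}

The integral statement was proved by Nesterenko and Suslin \cite{NS89} for rings with many units, and by Quillen for fields other than $\F_2$; see \cite{SW20}. Theorem \ref{intro:GL} contains both results. It also covers all commutative local rings with residue field other than $\F_2$, which answers a question of Mirzaii \cite[\S 3]{Mir16}. With coefficients in $\Z[1/2]$, the closest earlier work is that of Bernard, Miller and Sroka \cite{BMS24}, which extends \cite{KMP21}. They prove vanishing for $d\leq n-1$ over rings with invariant basis number whose stably free modules are free and whose complexes of partial bases are Cohen--Macaulay. These include the rings of stable rank $1$, where the two ranges agree, as well as Euclidean domains and certain arithmetic Dedekind domains, where their range can be better than ours by one. Theorem \ref{intro:GL} needs no such hypothesis. It applies, for instance, to all commutative rings of finite type over $\Z$ and to integral group rings of finite groups. The condition $\mu(A)\geq 2$ cannot be dropped from the integral statement, as Wang \cite{Wan26} has shown that the slope is at most $2/3$ for $A=\F_2$ and $A=\Z$.

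The proofs in \cite{NS89} and \cite{Sch15} use scalar matrices to compute the homology of affine groups. We work instead with Volodin's space $X_n(A)$, the union of the classifying spaces of the unitriangular subgroups of $GL_n(A)$ for all orderings of the basis. Suslin \cite{Sus82} proved that Volodin's $K$-groups are stable in Bass' range for all rings. The factor $2$ in his result for Quillen's $K$-groups comes from his theorem that $\tilde H_d(X_n(A);\Z)=0$ for $d<n/2$. Away from small primes we improve this as follows.

\begin{theorem}[Theorem \ref{thm:X}]\label{intro:X}
Let $A$ be a ring, $\Lambda\subset\Q$ a subring and $\mu=\mu(A\otimes\Lambda)$. Then $\tilde H_d(X_n(A);\Lambda)=0$ whenever $d\leq n-2$ and $d<(1-1/\mu)n$.
\end{theorem}

In Section \ref{sec:tri} we filter $X_n(A)$ by block decompositions and show that the first homology groups of the layers which can be non-zero are built from forests. This is in the spirit of the cellular methods of \cite{GKRW20}, though we do not use them. A leaf of a forest lets us kill homology by diagonal matrices, an idea that goes back to Quillen \cite{Qui72} and is central to \cite{NS89} and \cite{Sch15}. The main new step is Proposition \ref{prop:nilp} in Section \ref{sec:X}. It says that diagonal matrices with central entries and determinant $1$ act nilpotently on $H_d(X_n(A))$ for $d\leq n-2$. In Section \ref{sec:stab} we pass from $X_n(A)$ to the linear groups following Suslin's strategy. We do not study the first non-zero relative homology groups, nor the Euler classes of \cite{Sch15}.

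\medskip
\noindent{\bf Conventions}.
Rings are associative and unital, and a field has stable rank $1$. We fix a subring $\Lambda\subset\Q$ and write $A_\Lambda=A\otimes\Lambda$. Homology is taken with coefficients in $\Lambda$ unless others are indicated. For a simplicial set $Y$, we denote by $C(Y)$ its normalized chain complex over $\Lambda$, and by $\tilde C(Y)$ the quotient by the chains on the base point. For a complex $C$ of $G$-modules, $H_*(G,C)$ is hyperhomology. A group acts \emph{nilpotently} on a module if some power of its augmentation ideal annihilates the module. We write $e_{ij}(a)$ for the elementary matrices, $[n]=\{1,\dots,n\}$ and $1/\infty=0$.

\section{The homology of triangular groups}\label{sec:tri}

We first record some values of $\mu$.

\begin{example}\label{ex:mu}
(1) If $A$ is an algebra over a commutative ring $R$, then $\mu(A)\geq\mu(R)$.

(2) Let $R$ be commutative semi-local. Then $R^*$ maps onto $k^*$ for each residue field $k$ at a maximal ideal. So $\mu(R)$ is the minimum of the numbers $|k|-1$. By (1), we have $\mu(A\otimes\Z_{(p)})\geq p-1$ for every ring $A$.

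(3) If $A$ has many units, then $\mu(A)=\infty$. For suppose that $B=A/\sum_u(u^m-1)A$ is non-zero. Take central $a_1,\dots,a_{m+1}\in A$ all of whose non-empty subsums are units. The elements $a_1+\dots+a_j$ are central units, and so are their differences. They give $m+1$ distinct roots of $x^m-1$ in a residue field of the center of $B$, which is impossible.
\end{example}

Throughout, $U$ is a group of central units of a ring $A$. We will often make the following assumption on $A$, $U$ and an element $\mu\in\{2,3,\dots,\infty\}$.
\begin{itemize}
\item[$(*)$] For each integer $1\leq m<\mu$, the elements $u^m-1$ with $u\in U$ generate the unit ideal of $A_\Lambda$.
\end{itemize}

Let $I$ be a finite set and $GL_I(A)$ the group of invertible $I\times I$ matrices. We regard a strict partial order $P$ on $I$ as a set of pairs $(i,j)$. Let $N^P\subset GL_I(A)$ be the group of matrices with diagonal entries $1$ whose other entries vanish outside $P$. Note that $N^P\cap N^{P'}=N^{P\cap P'}$. \emph{Volodin's space} is the simplicial set
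\[
X_I=X_I(A)=\bigcup_P BN^P\subset BGL_I(A).
\]
For $I'\subset I$ we have $X_{I'}\subset X_I$. The group $T_I=U^I$ of diagonal matrices acts on $X_I$ by conjugation. We write $t_j(u)\in T_I$ for the matrix with $u$ in position $j$ and $1$ elsewhere on the diagonal, and $ST_I$ for the kernel of the product map $T_I\to U$. For $I=[n]$ we write $X_n$, $T_n$ and $ST_n$.

For partitions $\rho,\pi$ of $I$, we write $\rho\leq\pi$ if $\rho$ refines $\pi$. We denote by $\pi\vee ij$ the partition obtained from $\pi$ by merging the blocks of $i$ and $j$, and we put
\[
c(\pi)=|I|-(\text{number of blocks of }\pi).
\]
For a simplex $x=[g_1|\cdots|g_q]$ of $X_I$, let $\pi(x)$ be the finest partition for which all $g_a$ are block diagonal. Degeneracies do not change $\pi(x)$, and faces refine it. For a simplicial subset $Y\subset X_I$, the simplices with $\pi(x)\leq\pi$, respectively $\pi(x)<\pi$, therefore form simplicial subsets $Y_{\leq\pi}$ and $Y_{<\pi}$. Put
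\[
\gr_\pi Y=C(Y_{\leq\pi})/C(Y_{<\pi}).
\]
Then $C(X_I)$ has a finite $T_I$-stable filtration with quotients $\gr_\pi X_I$. We write $Q(I)$ for the quotient belonging to the partition with one block. The simplicial set $(X_I)_{\leq\pi}$ is the product of the $X_B$ over the blocks $B$ of $\pi$. So the Eilenberg--Zilber theorem gives a $T_I$-equivariant quasi-isomorphism
\begin{equation}\label{eqn:EZ}
\bigotimes_{B\in\pi}Q(B)\longrightarrow \gr_\pi X_I.
\end{equation}

Let $F$ be a forest with vertex set $I$ and oriented edges. We put
\[
A^{\otimes F}=\Lambda\otimes\bigotimes_{\text{edges }(i,j)\text{ of }F}A,
\]
the tensor products being over $\Z$. An element $t\in T_I$ acts on the factor $(i,j)$ by multiplication with $t_it_j^{-1}$. Let $\CC_\pi$ be the smallest class of $\Lambda[T_I]$-modules which is closed under quotients and extensions and which contains $A^{\otimes F}$ whenever the components of $F$ are the blocks of $\pi$.

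\begin{proposition}\label{prop:forest}
We have $H_d(\gr_\pi X_I)=0$ for $d<c(\pi)$, and $H_{c(\pi)}(\gr_\pi X_I)$ belongs to $\CC_\pi$.
\end{proposition}

\begin{proof}
The complex $\gr_\pi X_I$ has as basis the non-degenerate simplices $x$ with $\pi(x)=\pi$. It is the sum of the finitely many subcomplexes $\gr_\pi BN^P$. These are spanned by subsets of the basis, and their family is closed under intersections. By the Mayer--Vietoris spectral sequence, it suffices to prove the two assertions with $BN^P$ in place of $X_I$.

List the elements $\epsilon_1,\dots,\epsilon_b$ of $P$ in such a way that $(i,l)$ and $(l,j)$ precede $(i,j)$ whenever both lie in $P$. For $0\leq r\leq b$, let $G_r$ be the quotient of $N^P$ obtained by retaining only the entries at $\epsilon_1,\dots,\epsilon_r$. Its multiplication is
\begin{equation}\label{eqn:mult}
(gg')_{ij}=g_{ij}+g'_{ij}+\sum_{(i,l),(l,j)\in P}g_{il}g'_{lj}.
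\end{equation}
Thus $G_0=1$, $G_b=N^P$, and $G_r\to G_{r-1}$ is a central extension by $A$. Let $G_r^\pi\subset G_r$ be the subgroup of those $g$ with $g_{ij}=0$ whenever $i$ and $j$ lie in different blocks of $\pi$. We define $\pi(x)$ and $\gr_\pi BG_r$ as before, so that $(BG_r)_{\leq\pi}=BG_r^\pi$. We prove the two assertions for $\gr_\pi BG_r$, for all $\pi$, by induction on $r$. For $r=0$, the complex is $\Lambda$ if $c(\pi)=0$ and is zero otherwise.

Let $r\geq1$ and $\epsilon_r=(i,j)$. If $i$ and $j$ lie in different blocks of $\pi$, then $\gr_\pi BG_r=\gr_\pi BG_{r-1}$. Otherwise, $f:BG_r^\pi\to BG_{r-1}^\pi$ is a fibration with fibre $BA$. Put $Y=(BG_{r-1})_{<\pi}$. There is an exact sequence
\begin{equation}\label{eqn:K}
0\to K\to \gr_\pi BG_r\to C(BG_r^\pi)/C(f^{-1}Y)\to 0.
\end{equation}
The Serre spectral sequence of $f$ over the pair $(BG_{r-1}^\pi,Y)$ has constant coefficients because the extension is central. By induction, it shows that the right hand term of \eqref{eqn:K} has no homology in degrees $<c(\pi)$, and that its homology in degree $c(\pi)$ is $H_{c(\pi)}(\gr_\pi BG_{r-1})\in\CC_\pi$.

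The complex $K$ is spanned by the simplices $x$ with $\pi(x)=\pi$ for which $\rho=\pi(fx)$ is strictly finer than $\pi$. This means that $i$ and $j$ lie in different blocks of $\rho$, that $\rho\vee ij=\pi$, and that some $(i,j)$-entry of $x$ is non-zero. In particular, $c(\rho)=c(\pi)-1$. For such $\rho$, the sum in \eqref{eqn:mult} vanishes on $G_{r-1}^\rho$. So the preimage of $G_{r-1}^\rho$ in $G_r$ is the direct product $G_{r-1}^\rho\times A$. A face $x'$ of $x$ satisfies $\pi(x')<\pi$ precisely when $\pi(fx')<\rho$ or all its $(i,j)$-entries vanish. Hence
\[
K\cong\bigoplus_\rho\tilde C\big(\,(BG_{r-1}^\rho/(BG_{r-1})_{<\rho})\wedge BA\,\big)
\simeq\bigoplus_\rho \gr_\rho BG_{r-1}\otimes\tilde C(BA).
\]
By induction and the K\"unneth theorem, $K$ has no homology in degrees $<c(\pi)$, and
\[
H_{c(\pi)}(K)=\bigoplus_\rho H_{c(\rho)}(\gr_\rho BG_{r-1})\otimes A.
\]
Here $t\in T_I$ acts on the last factor by $t_it_j^{-1}$. Tensoring with this factor is right exact and has the effect of adding the edge $(i,j)$ to a forest. It therefore sends $\CC_\rho$ into $\CC_\pi$. The homology sequence of \eqref{eqn:K} completes the induction.
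\end{proof}

We will repeatedly use the following form of Nakayama's lemma.

\begin{lemma}\label{lem:Nak}
Let $G'\subset G$ be abelian groups and $C$ a non-negatively graded complex of $\Lambda[G]$-modules with $H_a(G',C)=0$ for $a<d$. Then $H_a(G,C)=0$ for $a<d$, and $H_d(G,C)$ is the module of coinvariants $H_d(G',C)_G$. If moreover $H_d(G,C)=0$ and $G$ acts nilpotently on $H_d(G',C)$, then $H_d(G',C)=0$.
\end{lemma}

\begin{proof}
The first assertions follow from the Hochschild--Serre spectral sequence
\[
H_a(G/G',H_b(G',C))\Rightarrow H_{a+b}(G,C).
\]
For the last, let $J$ be the augmentation ideal of $G$ and $H=H_d(G',C)$. Then $H=JH=J^2H=\dots=0$.
\end{proof}

\begin{corollary}\label{cor:layers}
Assume $(*)$. Let $|I|=n$, and let $\pi$ be a partition of $I$ without singleton blocks. Then
\begin{enumerate}
\item $H_d(T_I,\gr_\pi X_I)=0$ for $d<n$, and
\item $H_d(ST_I,\gr_\pi X_I)=0$ for $d<(1-1/\mu)n$.
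\end{enumerate}
\end{corollary}

\begin{proof}
Let $B$ be a block with $m\geq2$ elements, $F$ an oriented tree with vertex set $B$, and $l$ a leaf of $F$. The element $t_l(u)$ acts on $A^{\otimes F}$ as multiplication by $u^{\pm1}$ on the factor belonging to the edge at $l$, and as the identity on the other factors. Similarly, the element
\[
t_l(u)^m\prod_{j\in B}t_j(u)^{-1}\in ST_B
\]
acts by $u^{\pm m}$ on that factor only. By $(*)$, the coinvariants of $A^{\otimes F}$ under $T_B$ vanish, and so do those under $ST_B$ if $m<\mu$. The vanishing of coinvariants passes to quotients and extensions. Proposition \ref{prop:forest} and Lemma \ref{lem:Nak} therefore show that $H_d(T_B,Q(B))=0$ for $d<m$. They also show that $H_d(ST_B,Q(B))=0$ for $d<m-1$, and for $d=m-1$ if $m<\mu$.

Now (1) follows from \eqref{eqn:EZ} and the K\"unneth theorem. At most $n/\mu$ blocks have $\mu$ or more elements. So the same argument gives $H_d(\prod_BST_B,\gr_\pi X_I)=0$ for $d<n-n/\mu$. Since $\prod_BST_B\subset ST_I$, Lemma \ref{lem:Nak} yields (2).
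\end{proof}

\section{The homology of Volodin's space}\label{sec:X}

\subsection{Conjugation and nilpotence}

Elementary matrices do not act on $X_I$. But those which connect two different blocks of a simplex can be used to move it.

\begin{lemma}\label{lem:htpy}
Let $i\neq k$ be elements of $I$, and let $g$ be a product of matrices of the form $e_{ik}(a)$ and $e_{ki}(a)$. Let $M_{ik}\subset C(X_I)$ be the subcomplex spanned by the simplices $x$ for which $i$ and $k$ lie in different blocks of $\pi(x)$. Then $c_g(x)=g^{-1}xg$ defines a chain map $M_{ik}\to C(X_I)$. There is a map $h:M_{ik}\to C(X_I)$ of degree $1$ with $\partial h+h\partial=c_g-1$ and with the following properties.
\begin{enumerate}
\item For a simplex $x$, the chain $h(x)$ is a linear combination of simplices $y$ with $\pi(y)\leq\pi(x)\vee ik$.
\item The map $h$ commutes with the group $T'=\{t\in T_I\mid t_i=t_k\}$.
\item There is a $1$-cycle $\gamma$ of $X_{\{i,k\}}$ such that $h(x)=\gamma\times x$ for all $x\in C(X_{I\setminus\{i,k\}})$. Here $\times$ denotes the shuffle product followed by block sum.
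\end{enumerate}
\end{lemma}

\begin{proof}
Call a partial order $P$ on $I$ \emph{admissible} if $i$ and $k$ are incomparable and have the same predecessors and the same successors. In this case $e_{ik}(a)$ and $e_{ki}(a)$ normalize $N^P$, and both $P\cup\{(i,k)\}$ and $P\cup\{(k,i)\}$ are partial orders. Let $Y\subset X_I$ be the union of the $BN^P$ with $P$ admissible.

We have $M_{ik}\subset C(Y)$. Indeed, let $x$ be a simplex of $BN^{P'}$ with $i$ and $k$ in different blocks. Choose a strictly increasing function $(I,P')\to\Z$. Adding a suitable constant on the block of $k$, we obtain a function $\varphi$ with $\varphi(i)=\varphi(k)$. Then $P=\{(j,l)\mid\varphi(j)<\varphi(l)\}$ is admissible, and $x\in BN^P$.

Let $e$ be $e_{ik}(a)$ or $e_{ki}(a)$. Then $c_e$ preserves $C(Y)$. The usual homotopy for an inner automorphism,
\[
h_e[g_1|\cdots|g_q]=\sum_{r=0}^q(-1)^r[g_1|\cdots|g_r|\,e\,|e^{-1}g_{r+1}e|\cdots|e^{-1}g_qe],
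\]
satisfies $\partial h_e+h_e\partial=c_e-1$. It sends $C(Y)$ into $C(X_I)$ because, for admissible $P$, the group $N^P$ and the element $e$ lie together in $N^{P\cup\{(i,k)\}}$ or in $N^{P\cup\{(k,i)\}}$. Write $g=e_1\cdots e_b$ as a product of such matrices, and put
\[
h=\sum_{j=1}^b h_{e_j}\circ c_{e_1\cdots e_{j-1}}.
\]
Then $\partial h+h\partial=c_g-1$. Property (1) holds because all matrices involved are block diagonal for $\pi(x)\vee ik$. Property (2) holds because $T'$ centralizes the $e_j$. Finally, the $e_j$ commute with $GL_{I\setminus\{i,k\}}(A)$. This gives (3) with $\gamma=\sum_j[e_j]$.
\end{proof}

\begin{proposition}\label{prop:nilp}
For $d\leq n-2$, the group $ST_n$ acts nilpotently on $H_d(X_n)$.
\end{proposition}

\begin{proof}
For $\emptyset\neq S\subset[n]$, let $D_S\subset C(X_n)$ be the subcomplex spanned by the simplices $x$ for which $S$ is not contained in a block of $\pi(x)$. Put $Q_S=C(X_n)/D_S$. Let $J$ be the augmentation ideal of $ST_n$. We show by descending induction on $|S|$ that
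\[
J^{\,n-|S|}\cdot H_d(Q_S)=0.
\]
For $|S|=1$ we have $D_S=0$, so this proves the proposition. For $S=[n]$ we have $Q_S=Q([n])$, and $H_d(Q_S)=0$ by Proposition \ref{prop:forest}.

Let $S\neq[n]$ and $z\in J^{\,n-|S|-1}H_d(Q_S)$. Take any $i\in S$, $k\notin S$ and $u\in U$. Let $M\subset M_{ik}$ be the subcomplex spanned by the simplices for which the block of $k$ is disjoint from $S$. Then $D_{S\cup\{k\}}=D_S+M$. By induction, $z$ maps to zero in $H_d(Q_{S\cup\{k\}})$. So $z$ is represented by a chain $\xi\in M$ with $\partial\xi\in M\cap D_S$.

By Whitehead's lemma, we can apply Lemma \ref{lem:htpy} to $g=t_i(u)t_k(u)^{-1}$. For a simplex $x$ of $M$, the partitions $\pi(x)$ and $\pi(x)\vee ik$ have the same restriction to $S$. Hence $h(M\cap D_S)\subset D_S$. The equation
\[
c_g\xi-\xi=\partial h\xi+h\partial\xi
\]
now shows that $g$ fixes $z$. As $i\in S$, $k\notin S$ and $u\in U$ vary, the elements $g$ generate $ST_n$. Thus $Jz=0$.
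\end{proof}

\subsection{Equivariant homology}

For $S\subset I$ put
\[
C(I,S)=C(X_I)\Big/\sum_{j\in S}C(X_{I\setminus j}).
\]
This complex has as basis the non-degenerate simplices $x$ for which no element of $S$ forms a singleton block of $\pi(x)$. For instance, $C([n],\{n\})$ is the chain complex of the pair $(X_n,X_{n-1})$.

\begin{proposition}\label{prop:torus}
Assume $(*)$. If $S\neq\emptyset$, then $H_d(T_I,C(I,S))=0$ for $d<|I|$.
\end{proposition}

\begin{proof}
We use induction on $n=|I|$ and, for fixed $I$, descending induction on $|S|$. The complex $C(I,I)$ is filtered with quotients $\gr_\pi X_I$, where $\pi$ has no singleton blocks. So the case $S=I$, which includes the case $n=1$, follows from Corollary \ref{cor:layers} (1). If $S\neq I$, choose $i\in S$ and $k\in I\setminus S$. In view of the exact sequence
\[
0\to C(I\setminus k,S)\stackrel{\iota}{\longrightarrow}C(I,S)\to C(I,S\cup\{k\})\to0,
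\]
it suffices to show that $\iota$ induces zero on $H_d(T_I,-)$ for $d<n$.

Write $T_I=U_k\times T'$, where $U_k=t_k(U)$ and $T'$ is as in Lemma \ref{lem:htpy}. The group $T'$ acts on $C(I\setminus k,S)$ through the isomorphism $T'\cong T_{I\setminus k}$. By induction, $H_d(T',C(I\setminus k,S))=0$ for $d<n-1$. By Lemma \ref{lem:Nak}, the group $H_d(T',C(I\setminus k,S))$ maps onto $H_d(T_I,C(I\setminus k,S))$ for $d<n$. It is therefore enough to prove that the map
\begin{equation}\label{eqn:iota}
H_*(T',C(I\setminus k,S))\to H_*(T_I,C(I,S))
\end{equation}
is zero.

Consider the complexes
\[
L=C(I\setminus\{i,k\},S\setminus i)\ \subset\ L'=C(I\setminus k,S\setminus i).
\]
We have $L'/L=C(I\setminus k,S)$, and we also write $\iota$ for the map $L'\to C(I,S)$. Apply Lemma \ref{lem:htpy} to the monomial matrix $w=e_{ik}(1)e_{ki}(-1)e_{ik}(1)$, and note that $C(X_{I\setminus k})\subset M_{ik}$. By property (1), the homotopy $h$ sends $C(X_{I\setminus\{j,k\}})$ into $C(X_{I\setminus j})$ for $j\in S\setminus i$. The map $c_w$ sends $C(X_{I\setminus k})$ into $C(X_{I\setminus i})$, which is zero in $C(I,S)$. So $h$ induces a $T'$-equivariant map $h:L'\to C(I,S)$ with
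\[
\partial h+h\partial=-\iota,\qquad h(y)=\gamma\times y\quad\text{for }y\in L.
\]
Let $R$ and $R'$ be the bar resolutions of $\Z$ over $U_k$ and $T'$. A class in the source of \eqref{eqn:iota} is represented by a chain $z\in R'\otimes_{T'}L'$ whose boundary $y$ lies in $R'\otimes_{T'}L$. Then $\iota z=-\partial hz-hy$ is homologous to $\pm\gamma\times y$.

The product $\times$ is a $T_I$-equivariant chain map $\tilde C(X_{\{i,k\}})\otimes L\to C(I,S)$. The group $U_k$ acts trivially on $L$. Since $U$ is central, $T'$ acts trivially on $X_{\{i,k\}}$. We thus obtain a chain map
\[
\big(R\otimes_{U_k}\tilde C(X_{\{i,k\}})\big)\otimes\big(R'\otimes_{T'}L\big)\longrightarrow (R\otimes R')\otimes_{T_I}C(I,S).
\]
Now $X_{\{i,k\}}=BA\vee BA$, and $t_k(u)$ acts on the two summands by $u$ and $u^{-1}$. So the homology of the first factor in degree $1$ is $(A_\Lambda\oplus A_\Lambda)_{U_k}$, which is zero by $(*)$. Hence $\gamma$ is a boundary in the first factor. As $y$ is a cycle, $\gamma\times y$ is a boundary in the target. This shows that \eqref{eqn:iota} is zero.
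\end{proof}

To pass from relative to absolute homology we use Suslin's acyclicity theorem \cite{Sus82}; see also \cite[\S 5.1]{Bei14}. It asserts that for every ring $A$ we have
\begin{equation}\label{eqn:Suslin}
\tilde H_d(X_n(A);\Z)=0\qquad\text{for } n\geq 2d+1.
\end{equation}

\begin{corollary}\label{cor:torus}
Assume $(*)$. Then $H_d(T_n,\tilde C(X_n))=0$ for $d<n$.
\end{corollary}

\begin{proof}
Let $d_n\leq\infty$ be the least degree in which $H_*(T_n,\tilde C(X_n))$ is non-zero, and suppose that $d=d_n<n$. The last factor of $T_{n+1}$ acts trivially on $X_n$, so $H_d(T_{n+1},\tilde C(X_n))\neq0$. This group injects into $H_d(T_{n+1},\tilde C(X_{n+1}))$, by Proposition \ref{prop:torus} for $I=[n+1]$ and $S=\{n+1\}$. Hence $d_{n+1}\leq d_n$. Repeating the argument, we find $d_m\leq d$ for all $m\geq n$. For $m\geq 2d+1$ this contradicts \eqref{eqn:Suslin}.
\end{proof}

\subsection{The vanishing theorem}

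\begin{proposition}\label{prop:vanish}
Assume $(*)$.
\begin{enumerate}
\item If $d\leq n-2$ and $d<(1-1/\mu)n$, then $\tilde H_d(X_n)=0$.
\item If $\mu>n$, then the coinvariants $\tilde H_{n-1}(X_n)_{ST_n}$ vanish.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eqn:ST}
H_d(ST_n,\tilde C(X_n))=0\qquad\text{for }d<(1-1/\mu)n.
\end{equation}
This $T_n$-module has a finite filtration whose quotients are subquotients of the modules $H_d(ST_n,\gr_\pi X_n)$. If $\pi$ has no singleton block, the latter module is zero by Corollary \ref{cor:layers} (2). If $\{j\}$ is a block of $\pi$, then $t_j(U)$ acts trivially on $\gr_\pi X_n$. Since $T_n=ST_n\times t_j(U)$, the whole group $T_n$ then acts trivially on $H_d(ST_n,\gr_\pi X_n)$. So $T_n$ acts nilpotently on the module in \eqref{eqn:ST}. Now \eqref{eqn:ST} follows by induction on $d$ from Lemma \ref{lem:Nak} and Corollary \ref{cor:torus}.

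Next, apply Lemma \ref{lem:Nak} to the groups $1\subset ST_n$. Part (1) follows by induction on $d$ from \eqref{eqn:ST} and Proposition \ref{prop:nilp}. If $\mu>n$, then $n-1<(1-1/\mu)n$. In this case (1) and \eqref{eqn:ST} give
$\tilde H_{n-1}(X_n)_{ST_n}=H_{n-1}(ST_n,\tilde C(X_n))=0$.
\end{proof}

The conclusion of part (1) no longer mentions $U$. We may therefore use units which exist only after localization.

\begin{theorem}\label{thm:X}
Let $A$ be a ring and $\mu=\mu(A_\Lambda)$. Then $\tilde H_d(X_n(A);\Lambda)=0$ whenever $d\leq n-2$ and $d<(1-1/\mu)n$.
\end{theorem}

\begin{proof}
The map of additive groups $A\to A_\Lambda$ is an isomorphism on group homology with coefficients in $\Lambda$. By the spectral sequences of the central extensions $G_r\to G_{r-1}$ in the proof of Proposition \ref{prop:forest}, the same is true of $N^P(A)\to N^P(A_\Lambda)$ for each $P$. By Mayer--Vietoris, it is true of $X_n(A)\to X_n(A_\Lambda)$. If $\mu=1$ there is nothing to prove. Otherwise $(*)$ holds for the ring $A_\Lambda$ and the group of all its central units, and Proposition \ref{prop:vanish} (1) applies.
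\end{proof}

\section{Stability for linear groups and unstable $K$-groups}\label{sec:stab}

In this section, $A$ is a ring of finite stable rank, and we often drop it from the notation. Let $V_n$ be the simplicial set whose $q$-simplices are the sequences $(g_0,\dots,g_q)$ in $GL_n(A)$ for which all $g_a^{-1}g_b$ lie in a common group $N^P$. Volodin's unstable $K$-groups are $\pi_{i-1}V_n$. We need the following two classical results.

\begin{theorem}\label{thm:classical}\mbox{}
\begin{enumerate}
\item {\rm (Bass \cite{Bas64}, Vaserstein \cite{Vas69})} For $n>\sr(A)$ we have $GL_n=E_n\cdot GL_{n-1}$, and the map $GL_n\to K_1(A)$ is onto with kernel $E_n$.
\item {\rm (Suslin \cite{Sus82})} For $i\geq1$, the map $\pi_{i-1}V_{n-1}\to\pi_{i-1}V_n$ is onto for $n\geq i+\sr(A)$ and bijective for $n\geq i+\sr(A)+1$.
\end{enumerate}
\end{theorem}

Let $W_n\subset V_n$ be the component of $1$. It consists of the simplices with entries in $E_n$. The group $E_n$ acts freely on $W_n$ by left multiplication, with quotient $X_n$. Letting $T_n$ act by conjugation, we obtain an action of $E_n\rtimes T_n$ on $W_n$. The homotopy in the next proof is taken from Suslin's work; compare \cite{Sus82} and \cite[\S 2]{SuW92}.

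\begin{lemma}\label{lem:W}
For $0\leq b\leq n-\sr(A)-1$ we have $H_b(W_n,W_{n-1})=0$, and $E_n\rtimes T_n$ acts trivially on $H_b(W_n)$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:classical} (2), the pair $(W_n,W_{n-1})$ is $(n-\sr(A)-1)$-connected. This gives the first assertion. In particular, $H_b(W_{n-1})\to H_b(W_n)$ is onto.

Let $e=e_{jn}(a)$, and let $(g_0,\dots,g_q)$ be a simplex of $W_{n-1}$ belonging to the partial order $P$ on $[n-1]$. Each $g_r^{-1}eg_r$ differs from $1$ only in the last column above the diagonal. So $(g_0,\dots,g_r,eg_r,\dots,eg_q)$ is a simplex of $W_n$, belonging to the order obtained from $P$ by adjoining $n$ as greatest element. These simplices form a homotopy from the inclusion $W_{n-1}\subset W_n$ to its translate by $e$. The same argument applies to $e_{nj}(a)$, with $n$ as least element. Since these matrices generate $E_n$, this group acts trivially on $H_b(W_n)$.

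The element $t_n(u)$ acts as the identity on $W_{n-1}$, hence on $H_b(W_n)$. Conjugation by a permutation matrix is an automorphism of $W_n$. So every $t_j(u)$ acts as the identity on $H_b(W_n)$.
\end{proof}

\begin{proposition}\label{prop:compare}
Let $T\subset T_n$ be a subgroup, and put $G=E_n\rtimes T$ and $G'=E_{n-1}\rtimes T$. Let $1\leq d\leq n-\sr(A)$, and assume that $H_a(G,G')=0$ for $a<d$. Then the inclusion $(X_n,X_{n-1})\subset(BE_n,BE_{n-1})$ induces a surjection
\[
H_d(T,C(X_n)/C(X_{n-1}))\to H_d(G,G').
\]
\end{proposition}

\begin{proof}
Write $W=W_n$ and $W'=W_{n-1}$, and denote homotopy orbits by a subscript $hG$. We have $W_{hG}\simeq(X_n)_{hT}$ and $W'_{hG'}\simeq(X_{n-1})_{hT}$. The map in question is the composition
\[
H_d(W_{hG},W'_{hG'})\to H_d(W_{hG},W_{hG'})\to H_d(G,G').
\]
By Lemma \ref{lem:W} we have $H_{d-1}(W_{hG'},W'_{hG'})=0$. So the first map is onto. The second is the edge map of the spectral sequence
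\[
E^2_{a,b}=H_a(G,G';H_b(W))\Rightarrow H_{a+b}(W_{hG},W_{hG'}).
\]
For $b<d$ the coefficients are constant, again by Lemma \ref{lem:W}. Hence $E^2_{a,b}=0$ for $a,b<d$. All differentials starting at $(d,0)$ therefore vanish, and the edge map is onto.
\end{proof}

\begin{theorem}\label{thm:GL}
Assume that the elements $u-1$, for $u$ a central unit of $A$, generate the unit ideal of $A_\Lambda$. This holds if $1/2\in\Lambda$ or if $\mu(A)\geq2$. Then
\[
H_d(GL_n(A),GL_{n-1}(A);\Lambda)=0\qquad\text{for }d\leq n-\sr(A).
\]
\end{theorem}

\begin{proof}
If $1/2\in\Lambda$, the unit $u=-1$ shows that the assumption holds. Let $U$ be the group of all central units of $A$, so that $(*)$ holds with $\mu=2$. The case $d=0$ is trivial.

Let $n=\sr(A)+1$ and $d=1$. For $i\neq j$, the map $A_\Lambda\to H_1(GL_n)$ induced by $e_{ij}$ vanishes on $(u-1)A_\Lambda$, since $e_{ij}(ua)$ and $e_{ij}(a)$ are conjugate. So this map is zero. As $GL_n=E_n\cdot GL_{n-1}$, the map $H_1(GL_{n-1})\to H_1(GL_n)$ is onto.

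Now let $n\geq\sr(A)+2$. Propositions \ref{prop:torus} and \ref{prop:compare} show, by induction on $d$, that $H_d(E_n\rtimes T_n,E_{n-1}\rtimes T_n)=0$ for $d\leq n-\sr(A)$. For $m=n-1,n$, the homomorphism $GL_m\rtimes T_n\to K_1(A)$, $(g,t)\mapsto[g]$, is onto with kernel $E_m\rtimes T_n$. The relative Hochschild--Serre spectral sequence therefore gives
\[
H_d\big(T_n,C(BGL_n)/C(BGL_{n-1})\big)=H_d(GL_n\rtimes T_n,GL_{n-1}\rtimes T_n)=0
\]
in the same range. Every element of $T_n$ is the product of a central scalar matrix and an element of $GL_{n-1}$. So $T_n$ acts trivially on $H_*(GL_n,GL_{n-1})$. The theorem follows from Lemma \ref{lem:Nak} by induction on $d$.
\end{proof}

For the elementary groups in degree $n-1$ we will need units of $A$ itself. In the commutative case they are provided by the next lemma.

\begin{lemma}\label{lem:sr1}
Let $A$ be commutative of stable rank $1$, and assume that $\mu=\mu(A_\Lambda)\geq 2$. Then $(*)$ holds for $U=A^*$.
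\end{lemma}

\begin{proof}
Units of any quotient ring of $A$ lift to units of $A$. Indeed, if $aa'=1$ in the quotient, then the pair $(a,1-aa')$ is unimodular, and so some $a+c(1-aa')$ is a unit.

Suppose that $m<\mu$ and that all $u^m-1$ with $u\in A^*$ lie in a maximal ideal $\mathfrak m$ of $A_\Lambda$. Let $D$ be the image of $A$ in $k=A_\Lambda/\mathfrak m$. Then $k$ is the field of fractions of $D$. The group $D^*$ consists of $m$-th roots of unity, so it is finite. If $D$ is finite, then $D=k$, and $\mu(A_\Lambda)\leq m$, a contradiction.

So $D$ is infinite and contains a non-unit $a\neq0$. Put $b=\prod_{v\in D^*}(a-v)$, which is non-zero. For $c\in D$, the element $a$ is invertible modulo $1-abc$. It is therefore congruent to some $v\in D^*$. Thus $1-abc$ divides $b$, and hence it divides $1$. As $c$ varies, we obtain infinitely many units of $D$, again a contradiction.
\end{proof}

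\begin{theorem}\label{thm:E}
Let $\mu=\mu(A_\Lambda)$, and let $d\leq n-\sr(A)$ and $d<(1-1/\mu)n$. If $d=n-1$, assume that $\Lambda=\Z$ or that $A$ is commutative. Then
\[
H_d(E_n(A),E_{n-1}(A);\Lambda)=0.
\]
If $A$ is commutative, then also $H_d(SL_n(A),SL_{n-1}(A);\Lambda)=0$.
\end{theorem}

\begin{proof}
We argue by induction on $d$, the case $d=0$ being trivial. Let $d\geq1$. By Proposition \ref{prop:compare} with $T=1$, the map
\[
\phi:H_d(X_n,X_{n-1})\to H_d(E_n,E_{n-1})
\]
is onto. Suppose first that $d\leq n-2$. Since $d-1<(1-1/\mu)(n-1)$, Theorem \ref{thm:X} gives $\tilde H_d(X_n)=0=\tilde H_{d-1}(X_{n-1})$. So the source of $\phi$ is zero.

Suppose now that $d=n-1$. Then $\sr(A)=1$ and $\mu>n$. Condition $(*)$ holds for the group $U$ of central units of $A$, by definition if $\Lambda=\Z$ and by Lemma \ref{lem:sr1} if $A$ is commutative. By Proposition \ref{prop:vanish} (1) we have $\tilde H_{n-2}(X_n)=0$. Thus there is an exact sequence of $T_n$-modules
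\[
H_{n-1}(X_n)\to H_{n-1}(X_n,X_{n-1})\to\tilde H_{n-2}(X_{n-1})\to0.
\]
The composition of the first map with $\phi$ factors through $H_{n-1}(E_n)$, on which $ST_n\subset E_n$ acts trivially. It is zero by Proposition \ref{prop:vanish} (2). So $H_{n-1}(E_n,E_{n-1})$ is a quotient of $\tilde H_{n-2}(X_{n-1})$. The group $ST_{n-1}\subset E_{n-1}$ acts trivially on this quotient. By Proposition \ref{prop:vanish} (2) for $n-1$, the quotient is zero.

Let $A$ be commutative. If $n\geq\sr(A)+2$, then $SL_m/E_m=SK_1(A)$ for $m=n-1,n$, and we conclude with the spectral sequence
\[
H_a(SK_1(A),H_b(E_n,E_{n-1}))\Rightarrow H_{a+b}(SL_n,SL_{n-1}).
\]
There remains the case $n=\sr(A)+1$, $d=1$. It follows from $SL_n=E_n\cdot SL_{n-1}$ and the surjectivity of $H_1(E_{n-1})\to H_1(E_n)$.
\end{proof}

\begin{theorem}\label{thm:K}
Let $s\geq\sr(A)$ and $i\geq2$. In each of the cases {\rm (1)--(3)} of Theorem \ref{intro:K}, the map
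\[
\pi_iBGL_{n-1}^+(A)\otimes\Lambda\to\pi_iBGL_n^+(A)\otimes\Lambda
\]
is onto for $n\geq i+s$ and bijective for $n\geq i+s+1$.
\end{theorem}

\begin{proof}
Let $d$ be $i$ or $i+1$, and let $n\geq d+s$. By hypothesis in case (1), and by Example \ref{ex:mu} in the other cases, the number $\mu=\mu(A_\Lambda)$ satisfies
\[
\mu>1+\frac{i+1}{s}\geq 1+\frac{d}{n-d}=\frac{n}{n-d}.
\]
That is, $d<(1-1/\mu)n$. The equality $d=n-1$ forces $s=1$, so it occurs only in cases (1) and (3). By Theorem \ref{thm:E}, we have $H_a(E_n,E_{n-1};\Lambda)=0$ for $a\leq d$.

The group $E_m$ is perfect for $m\geq3$. We have $n-1\geq3$ except possibly in case (1) with $s=1$ and $n=3$. There $\mu(A)>2$, and the formula
\[
[\operatorname{diag}(u,u^{-1}),e_{12}(a)]=e_{12}((u^2-1)a)
\]
for central units $u$, together with its analogue for $e_{21}$, shows that $E_2$ is perfect as well. Let $m=n-1$ or $m=n$. Since $m>\sr(A)$, the group $E_m$ is normal in $GL_m$ with abelian quotient. So it is the maximal perfect subgroup, and $BE_m^+$ is the universal cover of $BGL_m^+$.

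Now $BE_{n-1}^+\to BE_n^+$ is a map of simply connected spaces whose relative homology with coefficients in $\Lambda$ vanishes in degrees $\leq d$. By the relative Hurewicz theorem, its localization at $\Lambda$ is $d$-connected. For $d=i$ this gives surjectivity, and for $d=i+1$ bijectivity.
\end{proof}

\begin{remark}\label{rmk:sharp}
The strict inequality $d<(1-1/\mu)n$ in Theorem \ref{thm:E} cannot be replaced with a weak one. For $A=\F_3$ we have $\mu=2$ and $H_1(SL_2(\F_3);\Z)=\Z/3$. For $A=\F_4$ we have $\mu=3$, and the Schur multiplier $\Z/2$ of $SL_2(\F_4)$ cannot map onto the Schur multiplier $(\Z/4)^2$ of $SL_3(\F_4)$.

Moreover, no finite set of excluded primes works for all $i$ and all commutative rings in Theorem \ref{thm:K}. For a prime $p\geq5$, Bendel, Nakano and Pillen \cite[\S 6]{BNP09} show that $H^{p-2}(SL_{p-1}(\F_p);\F_p)\neq0$, whereas $SL_\infty(\F_p)$ has trivial reduced homology with coefficients in $\F_p$ \cite{Qui72}. Hence $H_{p-1}(SL_n(\F_p),SL_{n-1}(\F_p);\F_p)\neq0$ for some $n\geq p$. For this $n$, the $p$-localization of $BSL_{n-1}(\F_p)^+\to BSL_n(\F_p)^+$ is not $(n-1)$-connected, so Bass' range fails at $p$. We do not know whether the slope $(p-2)/(p-1)$ for the elementary groups at an odd prime $p$ is optimal.
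\end{remark}

\begin{thebibliography}{GKRW20}

\bibitem[Bas64]{Bas64}
H.~Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES 22 (1964), 5--60.

\bibitem[Bas73]{Bas73}
H.~Bass, \emph{Some problems in ``classical'' algebraic $K$-theory}, Lecture Notes in Math. 342, Springer, 1973, 3--73.

\bibitem[Bei14]{Bei14}
A.~Beilinson, \emph{Relative continuous $K$-theory and cyclic homology}, arXiv:1312.3299.

\bibitem[BMS24]{BMS24}
C.~Bernard, J.~Miller and R.~J.~Sroka, \emph{Partial bases and homological stability of $GL_n(R)$ revisited}, arXiv:2405.09998.

\bibitem[BNP09]{BNP09}
C.~P.~Bendel, D.~K.~Nakano and C.~Pillen, \emph{On the vanishing ranges for the cohomology of finite groups of Lie type}, arXiv:0906.0026.

\bibitem[GKRW20]{GKRW20}
S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.

\bibitem[KMP21]{KMP21}
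A.~Kupers, J.~Miller and P.~Patzt, \emph{Improved homological stability for certain general linear groups}, arXiv:2106.12363.

\bibitem[LS19]{LS19}
J.-S.~Li and B.~Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. 62 (2019).

\bibitem[Mir16]{Mir16}
B.~Mirzaii, \emph{A Bloch--Wigner exact sequence over local rings}, arXiv:1603.03649.

\bibitem[NS89]{NS89}
Yu.~P.~Nesterenko and A.~A.~Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989), 121--146.

\bibitem[Qui72]{Qui72}
D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972), 552--586.

\bibitem[Sch15]{Sch15}
M.~Schlichting, \emph{Euler class groups, and the homology of elementary and special linear groups}, arXiv:1502.05424.

\bibitem[Sus82]{Sus82}
A.~A.~Suslin, \emph{Stability in algebraic $K$-theory}, Lecture Notes in Math. 966, Springer, 1982, 304--333.

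\bibitem[SuW92]{SuW92}
A.~A.~Suslin and M.~Wodzicki, \emph{Excision in algebraic $K$-theory}, Ann. of Math. 136 (1992), 51--122.

\bibitem[SW20]{SW20}
D.~Sprehn and N.~Wahl, \emph{Homological stability for classical groups}, arXiv:1812.08742.

\bibitem[Vas69]{Vas69}
L.~N.~Vaserstein, \emph{On the stabilization of the general linear group over a ring}, Math. USSR-Sb. 8 (1969), 383--400.

\bibitem[vdK76]{vdK76}
W.~van der Kallen, \emph{Injective stability for $K_2$}, Lecture Notes in Math. 551, Springer, 1976, 77--154.

\bibitem[vdK80]{vdK80}
W.~van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. 60 (1980), 269--295.

\bibitem[Wan26]{Wan26}
K.~Wang, \emph{Periodic families in the homology of $GL_n(\F_2)$}, arXiv:2601.12431.

\end{thebibliography}

\end{document}
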